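\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Finite-Type Maps to Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bishop and Rempe that every finite bordered Riemann surface is a branched cover of the disk with at most two critical values. We also answer their question of whether a uniformly perfect boundary guarantees a finite-type map to a compact hyperbolic surface. It does not. A plane domain does, however, have such maps to every compact hyperbolic surface if its complement has dimension uniformly greater than $1$, and this threshold is sharp.
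\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of the following maps, introduced by Epstein \cite{Ep}.

\begin{definition}
Let $X$, $Y$ be Riemann surfaces with $Y$ compact. A holomorphic map $f:X\to Y$ is of \emph{finite type} if it has no removable singularity at a puncture of $X$, and $f:X\setminus f^{-1}(S)\to Y\setminus S$ is a covering map for some finite set $S$. The points of the smallest such $S$ are the \emph{singular values} of $f$.
\end{definition}

Rational maps are examples, as are meromorphic functions in the Speiser class, and when $X\subset Y$ the basic iteration theory of those functions carries over \cite{Ep}. Bishop and Rempe \cite{BR} proved that every Riemann surface has a finite-type map to the sphere. When $Y$ is hyperbolic the Schwarz lemma restricts $X$, and much less is known. The introduction of \cite{BR} poses two problems about this case, and we settle both.

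The first is about \emph{finite} Riemann surfaces, by which we mean interiors of compact Riemann surfaces with non-empty boundary. Branched coverings are defined in the appendix.

\begin{conj}[\cite{BR}]\label{conj}
Every finite Riemann surface $U$ has a holomorphic branched covering $U\to\D$ with at most two critical values.
\end{conj}

Composing with the universal covering $\D\to Y$ then gives a finite-type map to any compact hyperbolic $Y$. Bishop \cite[\S16]{Bi15} constructed such coverings of the disk for certain $U$ by quasiconformal folding, and it is observed in \cite{BR} that the method reaches a dense set of each moduli space. We show that it is not necessary to perturb $U$.

\begin{thmx}\label{thmA}
For every finite Riemann surface $U$ and every sufficiently small $\epsilon>0$, there is a holomorphic branched covering $U\to\D$ whose critical values lie in $\{-\epsilon,\epsilon\}$. In particular, $U$ has a finite-type map with at most two singular values to every compact hyperbolic surface.
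\end{thmx}

The number two is optimal, since a branched cover of $\D$ with at most one critical value is a disk.

The second problem is about surfaces of infinite topological type. A hyperbolic surface has \emph{uniformly perfect boundary} if the hyperbolic lengths of its non-contractible closed curves have a positive lower bound. As noted in \cite{BR}, this is necessary for the existence of a finite-type map to a hyperbolic surface.

\begin{question}[\cite{BR}]\label{quest}
Does every hyperbolic Riemann surface with uniformly perfect boundary have a finite-type map to a compact hyperbolic surface?
\end{question}

The answer is negative, even if the target may depend on the source.

\begin{thmx}\label{thmB}
The Riemann surface $X_*$ of $w^2=\prod_{n\geq1}(1-2^{-n}z)$, $z\in\C$, is hyperbolic and has uniformly perfect boundary. Every holomorphic map from $X_*$ to a compact hyperbolic surface is constant.
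\end{thmx}

This leaves the problem of finding a condition which does suffice. Write $\mathcal H^s_\infty(E)$ for the infimum of $\sum(\diam E_i)^s$ over countable covers of $E$.

\begin{definition}
A compact set $K\subset\C$ with more than one point is \emph{thick} if there are $\alpha\in(0,1)$ and $c_0>0$ such that
\begin{equation}\label{thick}
\mathcal H^{1+\alpha}_\infty\big(K\cap\overline D(x,r)\big)\geq c_0r^{1+\alpha}\quad\text{for all }x\in K,\ 0<r\leq\diam K.
\end{equation}
\end{definition}

\begin{thmx}\label{thmC}
Let $K$ be thick, with $X:=\Chat\setminus K$ connected. There is $\varepsilon=\varepsilon(\alpha,c_0)>0$ with the following property. If $S$ is a closed discrete subset of $\D$ meeting every hyperbolic disk of radius $\varepsilon$, then there is a holomorphic branched covering $g:X\to\D$ whose critical points are simple and whose critical values lie in $S$. In particular, $X$ has a finite-type map to every compact hyperbolic surface.
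\end{thmx}

The requirement $\alpha>0$ cannot be dropped. For $0<\lambda<1/2$, let $K_\lambda$ be the Cantor set obtained from the unit square by repeatedly replacing each square with its four corner squares of relative side $\lambda$. Its dimension is $\log4/\log(1/\lambda)$. Each domain $X_\lambda:=\Chat\setminus K_\lambda$ has uniformly perfect boundary, because $K_\lambda$ is a uniformly perfect set (see \cite{Po}).

\begin{cor}\label{cantor}
The domain $X_\lambda$ has finite-type maps to all compact hyperbolic surfaces if and only if $\dim K_\lambda>1$. Moreover, for each compact hyperbolic $Y$ and all sufficiently small $\lambda$, every holomorphic map $X_\lambda\to Y$ is constant.
\end{cor}

\begin{rem}
These results give finite-type dynamical systems on every compact hyperbolic $Y$. By Theorem \ref{thmA}, any finite subsurface of $Y$ is the domain of one. The complement of a Cantor set can also occur. Take a non-constant $p:Y\to\Chat$ unramified over $\infty$, let $K$ be a finite disjoint union of copies of $K_{1/3}$ containing the critical values of $p$, and precompose the map of Theorem \ref{thmC} with $p$.
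\end{rem}

\begin{rem}
We do not decide whether every \emph{plane} domain with uniformly perfect boundary has a finite-type map to \emph{some} compact hyperbolic surface.
\end{rem}

Here is an outline of the proofs. For Theorem \ref{thmB}, we pull back a holomorphic $1$-form from the target. Its periods on successive handles of $X_*$ take finitely many values. Myrberg's argument \cite{My} shows that they are eventually periodic, much as in Szeg\H{o}'s theorem on power series with finitely many distinct coefficients \cite{Sz}. This periodicity is incompatible with regularity at $z=0$.

For Theorem \ref{thmA}, we begin with a covering of $\D$ whose critical points accumulate geometrically at several boundary points of $U$. A quasiconformal surgery moves the critical values into a fine finite set, at the cost of changing the moduli of $U$. Rauch's formula \cite{Ra} shows that the critical values further along the geometric sequences can cancel this error, one digit at a time. The density of true trees \cite{Bi14} then collapses the finite set to two points. The general strategy of absorbing errors in later stages of an infinite construction comes from \cite{BR}.

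For Theorem \ref{thmC} there are infinitely many moduli, and we keep the complex structure fixed. The function $g$ is built one scale at a time from Cauchy transforms of measures on $K$. At each scale a random perturbation makes the new critical points uniformly non-degenerate, in the spirit of Donaldson's estimated transversality \cite{Do}. A Newton step, implemented through Vitushkin's localization scheme \cite{Vi}, moves the older critical values toward $S$.

\section{Proof of Theorem \ref{thmB}}

\begin{notation}
Let
\[
\Theta(z):=\prod_{n\geq1}(1-2^{-n}z)\prod_{n\geq0}(1-2^{-n}/z),
\]
and let $X_\infty$ be the Riemann surface of $w^2=\Theta(z)$, $z\in\C\setminus\{0\}$. The second product has a holomorphic square root in $|z|>1$. So the parts of $X_*$ and $X_\infty$ over $|z|>1$ are isomorphic, and we call both $E$. We write $\iota(z,w):=(z,-w)$, and call a $1$-form $\omega$ \emph{odd} if $\iota^*\omega=-\omega$.

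Since $\Theta(4z)=2z^2\Theta(z)$, the map $\sigma(z,w):=(4z,\sqrt2zw)$ is an automorphism of $X_\infty$ commuting with $\iota$. The quotient $X_\infty/\langle\sigma\rangle$ is a compact surface of genus $2$. Norms of forms are taken in the hyperbolic metric.
\end{notation}

\begin{lem}\label{metric}
The hyperbolic metrics of $X_*$ and $X_\infty$ are comparable over $|z|\geq R$ for some $R$, and $X_*$ has uniformly perfect boundary.
\end{lem}

\begin{proof}
Both surfaces have positive genus and are non-compact, so both are hyperbolic. For large $|z|$, the unit ball about a point over $z$ lies in $E$, in either metric. By the Schwarz lemma, both metrics are then comparable there to the hyperbolic metric of $E$.

The injectivity radius of $X_\infty$ is bounded below. So a sufficiently short closed curve in $X_*$ lying over large $|z|$ is contained in an embedded disk in $E$. The rest of $X_*$ is compact.
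\end{proof}

\begin{lem}\label{myrberg}
Let $\omega$ be a bounded odd holomorphic $1$-form on the part of $X_\infty$ over $|z|>R$, or over $0<|z|<R$. If $\omega$ is exact, then $\omega=0$.
\end{lem}

\begin{proof}
Write $\omega=dF$. Then $F=O(|\log|z||)$ as $z$ approaches the puncture $\infty$ or $0$. So $(F-F\circ\iota)^2$ is a holomorphic function of $z$ with a removable singularity there. It vanishes at the points $2^n$, which accumulate at the puncture. Hence $F=F\circ\iota$, and $2\omega=d(F-F\circ\iota)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $f:X_*\to Y$ be holomorphic, with $Y$ compact and hyperbolic. Let $\omega$ be the pullback of a non-zero holomorphic $1$-form on $Y$. It suffices to show that $\omega=0$.

By the Schwarz lemma $f$ is $1$-Lipschitz, so $\omega$ is bounded. We have $\omega+\iota^*\omega=\varphi(z)\,dz$ with $\varphi$ entire. By Lemma \ref{metric} and the $\sigma$-invariance of the metric of $X_\infty$, $\varphi=O(1/|z|)$ on the circles $|z|=3\cdot4^j$. Thus $\varphi=0$, and $\omega$ is odd.

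Let $B$ be the part of $X_\infty$ over $3\leq|z|\leq48$. Consecutive blocks $\sigma^jB$ have connected intersection. So a closed form which is exact on each of a run of consecutive blocks is exact on their union. For $j\geq j_0$, with $j_0$ large, let $e_j\in H^1(B,\C)$ be the class of $(\sigma^j)^*\omega$. The maps $f\circ\sigma^j$ send a fixed set of generators of $H_1(B)$ to loops of bounded length in $Y$. Hence the $e_j$ take only finitely many values.

We claim that there is $N$ such that, for $i,j\geq j_0$,
\begin{equation}\label{window}
e_{i+l}=e_{j+l}\ \text{ for }0\leq l<N\quad\Longrightarrow\quad e_{i+N}=e_{j+N}.
\end{equation}
Otherwise, for each $N$ choose $i,j$ violating \eqref{window}, and consider the forms
\[
(\sigma^{i+N})^*\omega-(\sigma^{j+N})^*\omega .
\]
They are odd and uniformly bounded on $\bigcup_{l\geq-N}\sigma^lB$. They are exact on $\sigma^lB$ for $-N\leq l\leq-1$, and their classes on $B$ lie in a finite set not containing $0$. A subsequence converges to a bounded odd holomorphic form on $X_\infty$ which is exact on $\bigcup_{l\leq-1}\sigma^lB$ but not on $B$. This contradicts Lemma \ref{myrberg}.

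There are finitely many strings $(e_i,\dots,e_{i+N-1})$, so two of them coincide, say for $i$ and $i+m$ with $m\geq1$. By \eqref{window}, $e_{l+m}=e_l$ for all $l\geq i$. Lemma \ref{myrberg} now gives $(\sigma^m)^*\omega=\omega$ over large $|z|$.

Since $\omega$ is odd, $Q(z):=z^2\omega^2/dz^2$ is a meromorphic function on $\C$, and $Q(0)=0$. We have shown that $Q(4^mz)=Q(z)$ for large $|z|$, and hence for all $z$. Therefore $Q(z)=\lim_kQ(4^{-mk}z)=0$, and $\omega=0$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

Call $\Sigma\subset\D$ an \emph{$(R_0,\eta)$-net} if it is finite and every point of $\overline D(0,R_0)$ is within Euclidean distance $\eta$ of $\Sigma$. Theorem \ref{thmA} splits into the following two statements.

\begin{prop}\label{netprop}
For every finite Riemann surface $U$ there are $R_0<1$ and $\eta>0$ such that, for every $(R_0,\eta)$-net $\Sigma$, there is a holomorphic branched covering $U\to\D$ with critical values in $\Sigma$.
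\end{prop}

\begin{lem}\label{blaschke}
Let $R_0<1$ and $\eta>0$. For all sufficiently small $\epsilon>0$ there is a finite Blaschke product $\beta$, with critical values in $\{\pm\epsilon\}$, such that $\beta^{-1}(\{\pm\epsilon\})$ is an $(R_0,\eta)$-net.
\end{lem}

Indeed, take $\Sigma=\beta^{-1}(\{\pm\epsilon\})$ and compose the covering of Proposition \ref{netprop} with $\beta$. The last assertion of Theorem \ref{thmA} follows by composing with the universal covering, since $U$ has no punctures.

\begin{proof}[Proof of Lemma \ref{blaschke}]
Fix $R_1\in(R_0,1)$ and put $a:=\log(1/R_1)$. Bishop \cite{Bi14} proved that every planar continuum is a Hausdorff limit of trees $T=P^{-1}([-1,1])$, where $P$ is a polynomial with critical values $\pm1$. Apply this to $\overline D(0,R_1)$. Let $g_T$ be the Green function of $\Chat\setminus T$ with pole at $\infty$, extended by $0$. As $T\to\overline D(0,R_1)$, Carath\'eodory's kernel theorem gives $g_T\to\log(|z|/R_1)$ locally uniformly in $|z|>R_1$. So the boundary of $\{g_T<a\}$ tends to the unit circle. Fix $T$ very close to $\overline D(0,R_1)$, and let $n:=\deg P$.

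Let $N:=\lfloor\log(1/\epsilon)/(na)\rfloor$, and let $P_N$ be $P$ followed by the $N$th Chebyshev polynomial. Its critical values lie in $\{\pm1\}$. So $\Omega:=\{|P_N|<1/\epsilon\}$ is a Jordan domain, which $P_N$ maps properly onto a disk. As $\epsilon\to0$, we have $(nN)^{-1}\log|P_N|\to g_T$ locally uniformly off $T$, and the set $P_N^{-1}(\{\pm1\})$ becomes dense in $T$. Hence for all small $\epsilon$, the normalized Riemann map $\psi:\D\to\Omega$ is as close to the identity on any given compact set as we wish, provided $T$ was chosen suitably. Take $\beta:=\epsilon P_N\circ\psi$.
\end{proof}

The rest of the section proves Proposition \ref{netprop}. We may assume that $U$ is not a disk. Its double $\widehat U$ then has genus $\hat g\geq1$.

\begin{notation}
Let $Q(U)$ be the real vector space of holomorphic quadratic differentials on $U$ which are real on $\partial U$, and let $m:=\dim Q(U)$. We use the following facts about the reduced Teichm\"uller space $\mathcal T$ of $U$ (see \cite{Ea}). It is a real-analytic manifold of dimension $m$. The projection to $\mathcal T$ from the unit ball of Beltrami coefficients is real-analytic, and it is continuous under almost everywhere convergence with norms bounded away from $1$. The cotangent space at a surface $U'$ is $Q(U')$, under the pairing $\operatorname{Re}\int q\nu$.
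\end{notation}

\begin{definition}
By \cite{Ah} there is a proper holomorphic map $p:U\to\D$. After composing with a power map, we may assume $\deg p>4\hat g-4$. A non-zero $q\in Q(U)$ has $4\hat g-4$ zeros on $\widehat U$, so it does not vanish at every point of $p^{-1}(1)\subset\partial U$. Hence there are $p_1,\dots,p_m\in p^{-1}(1)$ at which evaluation is an isomorphism $Q(U)\to\mathbb R^m$.

The map $z+1/z$ sends $\{1/2<|z|<2\}$ two-to-one onto the interior of an ellipse, with two simple critical points. Precomposing with a universal covering and postcomposing with a Riemann map gives a branched covering $b:\D\to\D$ with two critical values. It satisfies $b\circ\gamma=b$ for a hyperbolic automorphism $\gamma$, whose attracting fixed point we take to be $1$. We set
\[
G:=b\circ p:U\to\D.
\]
This is a branched covering with finitely many critical values. Fix a critical point $c_*$ of $b$. For large $j$, let $c_{k,j}$ be the preimage under $p$ of $\gamma^j(c_*)$ near $p_k$. It is a simple critical point of $G$.
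\end{definition}

We now allow each critical point to move its critical value independently.

\begin{definition}
Choose $r>0$ and $R_0<1$ so that the closed disks of radius $r$ about the critical values of $G$ are disjoint and lie in $D(0,R_0)$. For a critical point $c$ with $v_c:=G(c)$, let $V_c$ be the component of $G^{-1}(D(v_c,r))$ containing $c$. Fix a smooth $\chi$ with compact support in $\D$ and equal to $1$ near $0$. For a family $t=(t_c)$ of complex numbers with $\|t\|:=\sup|t_c|$ small, put
\[
G_t:=G+t_c\,\chi\big((G-v_c)/r\big)\ \text{ on each }V_c,\qquad G_t:=G\ \text{ elsewhere.}
\]
On $V_c$, the map $G_t$ is $G$ followed by a diffeomorphism of $D(v_c,r)$ which is a translation near $v_c$. So $G_t$ is quasiregular, with Beltrami coefficient $\mu_t=O(\|t\|)$. Let $U_t$ be $U$ with the complex structure given by $\mu_t$. Then $G_t:U_t\to\D$ is holomorphic, with critical values $v_c+t_c$.
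\end{definition}

If all $v_c+t_c$ lie in $\Sigma$, then $G_t$ is a branched covering by Lemma \ref{criterion}. So it suffices to find such a $t$ with $U_t=U$ in $\mathcal T$.

\begin{notation}
Choose disjoint symmetric coordinate disks $\zeta_k:N_k\to\D$ in $\widehat U$, with $\zeta_k(p_k)=0$ and $\zeta_k$ real on $\partial U$. Extend $\mu_t$ to $\widehat U$ by reflection. Let $\phi_{k,t}$ be the quasiconformal self-map of $\D$ which fixes $0$ and $1$ and makes $\zeta_{k,t}:=\phi_{k,t}\circ\zeta_k$ conformal for $\mu_t$. Put
\[
w_{k,j}(t):=|\zeta_{k,t}(c_{k,j})|^2,\qquad\lambda_{k,j}(t):=1/G_t''(c_{k,j}),
\]
where derivatives are taken in the coordinate $\zeta_{k,t}$.

Take local coordinates on $\mathcal T$ centered at $U$, and let $\Psi(t)\in\mathbb R^m$ be the coordinates of $U_t$. Write the differential of the $l$th coordinate at $U_t$ as $\nu\mapsto-\pi^{-1}\operatorname{Re}\int q_l^t\nu$, with $q^t_l\in Q(U_t)$. By the choice of the $p_k$, we can arrange that $q_l^0(p_k)=\delta_{lk}$ in the coordinate $\zeta_k$. As $\|t\|\to0$, $q_l^t$ read in $\zeta_{k,t}$ converges locally uniformly to $q_l^0$ read in $\zeta_k$. We may therefore fix $r_1>0$ and $j_0$ so that $G_t$ and $\Psi(t)$ are defined, $V_{c_{k,j}}\subset N_k$, and
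\begin{equation}\label{almostid}
|q_l^t(c_{k,j})-\delta_{lk}|\leq\frac1{2m}\quad\text{for }\|t\|\leq r_1,\ j\geq j_0.
\end{equation}
Below, $\|t\|\leq r_1$ and $j\geq j_0$. Constants, including those in $\asymp$, do not depend on $t$, $j$ or $\eta$.
\end{notation}

\begin{lem}[Rauch's formula]\label{rauch}
If only $t_c$ is varied, where $c=c_{k,j}$, with velocity $\tau$, then
\[
\dot\Psi_l=\operatorname{Re}\big(\tau\,\lambda_{k,j}(t)\,q_l^t(c)\big).
\]
\end{lem}

\begin{proof}
We have $\dot G_t=\tau\chi_c$, where $\chi_c$ has compact support in $V_c$ and equals $1$ near $c$. The infinitesimal Beltrami coefficient on $U_t$ is $\nu=\tau\,\dbar\chi_c/G_t'$. By Stokes' theorem, $\int q\nu=-\pi\tau\operatorname{Res}_c(q/G_t')=-\pi\tau\,q(c)/G_t''(c)$.
\end{proof}

\begin{lem}\label{weights}
There is $C_1>1$ such that the following hold.
\begin{enumerate}
\item $|\lambda_{k,j}(t)|\asymp w_{k,j}(t)$.
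\item $w_{k,j_0}(t)\asymp1$, $w_{k,j+1}(t)\geq w_{k,j}(t)/C_1$, and $w_{k,j}(t)\to0$ as $j\to\infty$.
\item If $t$ and $t'$ differ only at the points $c_{1,j_1},\dots,c_{m,j_m}$, then $w_{k,j_k}(t')\asymp w_{k,j_k}(t)$ for each $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c=c_{k,j}$ and $\kappa:=\gamma'(1)\in(0,1)$. In the coordinate $\zeta_k$, the diameter of $V_c$, the distance from $c$ to $\partial V_c$, and $|\zeta_k(c)|$ are all $\asymp\kappa^j$. The maps $\phi_{k,t}$ are uniformly quasisymmetric. This gives (2). It also shows that in the coordinate $\zeta_{k,t}$ the same three quantities are $\asymp s:=w_{k,j}(t)^{1/2}$.

A square root of $G_t-G_t(c)$ maps $V_c$ conformally onto a domain whose boundary is at distance $\asymp1$ from $0$. Koebe's theorem gives $|G_t''(c)|\asymp s^{-2}$, which is (1).

For (3), take $j=j_k$. The map $\phi_{k,t'}\circ\phi_{k,t}^{-1}$ is a uniformly quasiconformal self-map of $\D$ fixing $0$, and it is conformal on $\{Cs<|z|<1\}$ for some constant $C$. If $Cs\geq1/2$, then (3) is clear. Otherwise, by quasisymmetry, the image of the circle $|z|=Cs$ lies between two circles about $0$ of radii $\asymp w_{k,j}(t')^{1/2}$. The annulus outside this image has the same modulus as $\{Cs<|z|<1\}$, and (3) follows.
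\end{proof}

\begin{lem}\label{digit}
There is $C_2>1$ with the following property. Let $\Sigma$ be an $(R_0,\eta)$-net with $\eta\leq r_1/4$, and let $\|t\|\leq r_1/2$. Choose indices $j_k\geq j_0$, put $w_k:=w_{k,j_k}(t)$, and assume
\[
C_2|\Psi(t)|\leq\tfrac14r_1\min_kw_k .
\]
Then there is $t'$, differing from $t$ only at the points $c=c_{k,j_k}$, with $v_c+t'_c\in\Sigma$ at these points, and
\[
\|t'-t\|\leq\tfrac14r_1+\eta,\qquad|\Psi(t')|\leq C_2\eta\max_kw_k,\qquad w_{k,j_k}(t')\geq w_k/C_2.
\]
\end{lem}

\begin{proof}
Regard $\Psi$ as a function of the $m$ complex parameters $t_{c_{k,j_k}}$. Let $e_k$ be the vector field which moves the $k$th parameter with velocity $1/\lambda_{k,j_k}$. By Lemma \ref{rauch} and \eqref{almostid}, the matrix $(d\Psi_l(e_k))$ is within $1/2$ of the identity in operator norm. So the segment from $\Psi(t)$ to $0$, traversed in unit time, lifts to a path tangent to the real span of the $e_k$.

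By Lemma \ref{weights}(1) and (3), the speed of the lift is at most $C|\Psi(t)|/\min w_k$. If $C_2\geq C$, the lift therefore stays within $r_1/4$ of $t$, and it ends at a zero of $\Psi$. Now move each of the $m$ parameters by at most $\eta$, so that its critical value lies in $\Sigma$. The remaining bounds follow from Lemmas \ref{rauch} and \ref{weights}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{netprop}]
Put $\theta:=r_1/(4C_2)$, and take $\eta\leq r_1/8$ with $C_1^2C_2^2\eta/\theta\leq1/2$. Start with $t$ such that $|t_c|\leq\eta$ and $v_c+t_c\in\Sigma$ for every $c$. Then $\Psi(t)=O(\eta)$. After decreasing $\eta$, Lemma \ref{weights}(2) gives
\begin{equation}\label{invariant}
w_{k,i_k}(t)>C_1|\Psi(t)|/\theta\qquad(1\leq k\leq m)
\end{equation}
with $i_k=j_0$.

Suppose that \eqref{invariant} holds and $E:=|\Psi(t)|>0$. Let $j_k$ be the first index greater than $i_k$ with $w_{k,j_k}(t)\leq C_1E/\theta$. By Lemma \ref{weights}(2), $w_{k,j_k}(t)>E/\theta$. Lemma \ref{digit} then gives $t'$ with
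\[
|\Psi(t')|\leq C_1C_2\eta E/\theta\leq E/2,\qquad w_{k,j_k}(t')\geq\frac{E}{C_2\theta}>C_1|\Psi(t')|/\theta .
\]
So \eqref{invariant} holds for $t'$ and the indices $j_k$, and we can repeat the step. Each coordinate is altered at most once, so throughout we have $\|t\|\leq r_1/4+2\eta\leq r_1/2$.

Either the process stops at a zero of $\Psi$, or the parameters converge coordinatewise. In the second case the coefficients $\mu_t$ converge almost everywhere, and the limit is a zero of $\Psi$. In both cases we obtain $t$ with $U_t$ conformally equivalent to $U$ and $v_c+t_c\in\Sigma$ for all $c$.
\end{proof}

\section{Approximation off a Thick Set}

This section collects the analytic tools for Theorem \ref{thmC}.

\begin{notation}
From now on $K$ satisfies \eqref{thick}, $\diam K=1$, $X=\Chat\setminus K$ is connected, and $d(z):=\dist(z,K)$. The letters $C$, $c$ denote positive constants depending only on $\alpha$ and $c_0$. In this section we fix a scale $0<\rho\leq1$, a maximal $\rho$-separated set $\mathcal N\subset K$, and a weight $\delta:\C\to(0,1]$ satisfying
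\begin{equation}\label{weight}
\delta(w)\leq4\,\delta(z)\,(1+|z-w|/\rho).
\end{equation}
The numerical exponents below are chosen for convenience and are not optimal.
\end{notation}

\begin{lem}\label{hlemma}
For each $x\in K$ there is a continuous function $h_x=h_{x,\rho}$ on $\Chat$, holomorphic off $K\cap\overline D(x,\rho)$, such that
\[
|h_x|\leq C,\qquad|h_x(z)-h_x(w)|\leq C(|z-w|/\rho)^\alpha,
\]
and, for $|z-x|\geq10\rho$,
\[
\Big|\frac{z-x}{\rho}\,h_x(z)-1\Big|\leq\frac14,\qquad\Big|\frac{(z-x)^2}{\rho}\,h_x'(z)+1\Big|\leq\frac14 .
\]
Moreover $h_x(z)=\rho/(z-x)+O(|z|^{-2})$ at $\infty$.
\end{lem}

\begin{proof}
By \eqref{thick} and Frostman's lemma \cite[Theorem 8.8]{Ma}, the set $K\cap\overline D(x,\rho)$ carries a probability measure $\nu$ with $\nu(D(z,s))\leq C(s/\rho)^{1+\alpha}$ for all $z$ and $s$. Put $h_x(z):=\rho\int(z-\zeta)^{-1}d\nu(\zeta)$. The estimates for $|z-x|\geq10\rho$ are immediate. For the others, rescale so that $\rho=1$ and use
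\[
\int_{|z-\zeta|<s}\frac{d\nu}{|z-\zeta|}\leq Cs^\alpha,\qquad s\int_{|z-\zeta|\geq s}\frac{d\nu}{|z-\zeta|^2}\leq Cs^\alpha,
\]
with $s=1$ for the bound and $s$ comparable to $|z-w|$ for the H\"older estimate.
\end{proof}

\begin{definition}
A continuous function $u$ on $\Chat$ is \emph{$(\theta,m)$-small} if, for all $z,w\in\C$ with $|z-w|\leq\rho$,
\[
|u(z)|\leq\theta\,\delta(z)\,(1+d(z)/\rho)^{-m},\qquad|u(z)-u(w)|\leq\theta\,\delta(z)\,(|z-w|/\rho)^\alpha .
\]
An \emph{atom} at $x$ is a function $E$ which is holomorphic off $\overline D(x,4\rho)$, is $O(|z|^{-200})$ at $\infty$, and satisfies $|E|\leq1$ and $|E(z)-E(w)|\leq(|z-w|/\rho)^\alpha$ on $\C$.
\end{definition}

\begin{lem}\label{sum}
If $E_x$ is an atom at $x$ and $|a_x|\leq\theta$ for each $x\in\mathcal N$, then $\sum a_x\delta(x)E_x$ is $(C\theta,197)$-small. The terms with $|x-z|\geq R\rho$ contribute at most $C\theta\delta(z)(1+R)^{-197}$ to its modulus at $z$.
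\end{lem}

\begin{proof}
By the maximum principle and Cauchy's estimates, both $|E_x(z)|$ and the quotient $|E_x(z)-E_x(w)|/(|z-w|/\rho)^\alpha$, for $|z-w|\leq\rho$, are at most $C(1+|z-x|/\rho)^{-200}$. Now use \eqref{weight} and sum over the $\rho$-separated set $\mathcal N$.
\end{proof}

\begin{lem}\label{vitushkin}
Let $f$ be holomorphic in $X$, with $|f|\leq\theta\delta\,(d/\rho)^{-149}$ wherever $d\geq\rho/2$. Then there is a $(C\theta,149)$-small function $u$, holomorphic in $X$, such that
\[
|u-f|\leq C\theta\delta\,(d/\rho)^{-197}\quad\text{wherever }d\geq2\rho .
\]
\end{lem}

\begin{proof}
Let $F:=f\cdot\min(1,\max(0,d/\rho-1))$, extended by $0$ to $K$. By Cauchy's estimates, $F$ is Lipschitz with $|\nabla F|\leq C\theta\delta/\rho$, and it is $(C\theta,149)$-small. The function $\dbar F$ is supported in $\{d\leq2\rho\}$. Partition this set into Borel sets $B_x\subset\overline D(x,3\rho)$, $x\in\mathcal N$, and let $F_x$ be the Cauchy transform of $\mathbf 1_{B_x}\dbar F$. Then $F=\sum F_x$ by Liouville's theorem, and
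\[
|F_x|\leq C\theta\delta(x),\qquad|F_x(z)-F_x(w)|\leq C\theta\delta(x)(|z-w|/\rho)^\alpha .
\]

Expand $F_x$ and $h_x$ at $\infty$ in powers of $\rho/(z-x)$. The series of $h_x$ begins with coefficient $1$ and has bounded coefficients. Solving a triangular system, we find a polynomial $H_x$ in $h_x$, of degree at most $199$ and with coefficients bounded by $C\theta\delta(x)$, such that $F_x-H_x=O(|z|^{-200})$. Thus $F_x-H_x$ is $C\theta\delta(x)$ times an atom. Put
\[
u:=\sum H_x=F-\sum(F_x-H_x),
\]
and apply Lemma \ref{sum}.
\end{proof}

The last tool is a quantitative form of Sard's theorem.

\begin{lem}\label{sard}
Let $G$, $H$ be holomorphic in $D(0,1/2)$, with $|G'|\leq\Lambda$ and $\Lambda^{-1}\leq|H'|\leq\Lambda$. Let $0<\mu\leq1$. The set of $a\in\C$ for which
\begin{equation}\label{bad}
|G'(z)+aH'(z)|+|G''(z)+aH''(z)|\leq\mu\quad\text{for some }z\in D(0,1/10)
\end{equation}
has area at most $C\Lambda^6\mu$.
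\end{lem}

\begin{proof}
Let $\varphi:=-G'/H'$. On $D(0,1/4)$ we have $|\varphi''|\leq C\Lambda^2$ and $|H''|\leq C\Lambda$. Since $\varphi-a=-(G'+aH')/H'$, the inequality in \eqref{bad} implies $|\varphi(z)-a|\leq\Lambda\mu$ and $|\varphi'(z)|\leq C\Lambda^3\mu$.

Cover $D(0,1/10)$ by $C/\mu$ disks of radius $\sqrt\mu/100$. If one of them contains such a point $z$, then the oscillation of $\varphi$ on it is at most $C\Lambda^3\mu$. So all the values $a$ arising from that disk lie in a set of area at most $C\Lambda^6\mu^2$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

\begin{notation}
Put $\theta:=10^{-3}$. We will choose a large $L$, depending only on $\alpha$ and $c_0$, and then a much larger $M$. The letter $C'$ denotes constants which may also depend on $L$, but not on $M$. Finally, $\varepsilon$ is chosen so that the hypothesis on $S$ gives
\begin{equation}\label{mesh}
\dist(a,S)\leq M^{-197}(1-|a|)\quad\text{for all }a\in\D,
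\end{equation}
where $\dist$ is Euclidean distance. Let $A:=L^{12}$ and $\rho_n:=A^{-n}$, and divide $X$ into the zones
\[
Z_0:=\{d\geq L\rho_1\}\cup\{\infty\},\qquad Z_n:=\{L\rho_{n+1}\leq d<L\rho_n\}\quad(n\geq1).
\]
For $z\in Z_n$ with $n\geq1$, put
\[
\mu(z):=\begin{cases}L^{-140}&\text{if }d(z)<\rho_n,\\ L^{-1400}&\text{if }d(z)\geq\rho_n.\end{cases}
\]
Non-degeneracy will be measured by
\[
J(g,z):=d(z)|g'(z)|+d(z)^2|g''(z)| .
\]
We write $\varrho$ for hyperbolic distance in $\D$, so that $1-|a|\leq2e^{\varrho(a,b)}(1-|b|)$.
\end{notation}

We will use the following consequences of the Schwarz--Pick lemma without further comment. If $g:X\to\D$ is holomorphic, then $1-|g|$ is comparable to $1-|g(z)|$ on $D(z,d(z)/2)$. On that disk, $|g^{(j)}|\leq C(1-|g(z)|)\,d(z)^{-j}$ for $j=1,2,3$.

Fix $x_0\in K$ and let $g_0:=A^{-2}h_{x_0,\rho_1}$.

\begin{prop}\label{sequence}
There are continuous maps $g_n:\Chat\to\D$, $n\geq1$, holomorphic in $X$, such that the following hold with $\delta_n:=1-|g_n|$.
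\begin{enumerate}
\item For $n\geq0$ and $z,w\in\C$, $\ \varrho(g_n(z),g_n(w))\leq\log\big(1+(|z-w|/\rho_n)^\alpha\big)$.
\item For $n\geq1$, $g_n-g_{n-1}=u_n+P_n$, where $u_n$ is $(L^{-3000},149)$-small and $P_n$ is $(\theta,197)$-small, for the scale $\rho_n$ and the weight $\delta_{n-1}$.
\item For $n\geq1$ and $z\in Z_n$, $\ J(g_n,z)\geq10\mu(z)\delta_{n-1}(z)$.
\item For $n\geq0$, every critical point $c\in X$ of $g_n$ satisfies
\[
\dist(g_n(c),S)\leq(\rho_n/d(c))^{197}\delta_n(c).
\]
\end{enumerate}
\end{prop}

Before constructing the sequence, we show that non-degeneracy, once achieved, survives all later steps.

\begin{lem}\label{persist}
Suppose that \emph{(2)} and \emph{(3)} hold for $1\leq n\leq N$. Then $g_N$ has no critical point in $Z_0$. For $1\leq n\leq N$ and $z\in Z_n$,
\begin{equation}\label{morse}
\tfrac12\leq\delta_N(z)/\delta_{n-1}(z)\leq2,\qquad J(g_N,z)\geq\mu(z)\delta_N(z).
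\end{equation}
\end{lem}

\begin{proof}
Let $z\in Z_n$ with $n\geq1$, and write $d=d(z)$. By (2),
\[
|\delta_m(z)/\delta_{m-1}(z)-1|\leq2\theta(1+d/\rho_m)^{-149},
\]
and the product over $m\geq n$ gives the first assertion of \eqref{morse}. By (2) and Cauchy's estimates on $D(z,d/2)$,
\[
J(g_N-g_n,z)\leq C\delta_{n-1}(z)\big((\rho_{n+1}/d)^{197}+L^{-3000}\big).
\]
Here $(\rho_{n+1}/d)^{197}\leq L^{-197}$ always, and $(\rho_{n+1}/d)^{197}\leq L^{-2364}$ if $d\geq\rho_n$. For large $L$ the right side is therefore at most $\mu(z)\delta_{n-1}(z)$. Together with (3), this gives the second assertion.

For finite $z\in Z_0$, Lemma \ref{hlemma} and (2) give
\begin{equation}\label{zonezero}
|g_0'(z)|\geq cA^{-3}(1+d)^{-2},\qquad|g_N'(z)-g_0'(z)|\leq CA(\rho_1/d)^{150}.
\end{equation}
Since $d\geq L\rho_1$, the second bound is less than half of the first when $L$ is large. At $\infty$, $g_0$ has a simple zero and $g_N-g_0=O(|z|^{-149})$.
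\end{proof}

For $n=0$, property (1) holds for large $L$, since
\[
|g_0|\leq CA^{-2},\qquad|g_0(z)-g_0(w)|\leq CA^{-1}\min(1,|z-w|^\alpha).
\]
Property (4) holds by \eqref{mesh}, since $g_0$ has no critical point in $Z_0$.

\begin{notation}
Assume that $g_0,\dots,g_N$ have been constructed. Write $g:=g_N$, $\delta:=\delta_N$, $\rho:=\rho_{N+1}$ and $t(z):=d(z)/\rho$. By (1),
\begin{equation}\label{slow}
\delta(w)\leq2\delta(z)\big(1+(|z-w|/A\rho)^\alpha\big).
\end{equation}
In particular \eqref{weight} holds, so the previous section applies.
\end{notation}

We first define $u=u_{N+1}$, whose purpose is to correct the critical values.

\begin{definition}
Let $\mathcal C$ be the finite set of critical points $c$ of $g$ with $t(c)\geq M/2$. Taking $M\geq2L$, Lemma \ref{persist} shows that $\mathcal C\subset Z_1\cup\dots\cup Z_N$ and
\begin{equation}\label{second}
d(c)^2|g''(c)|\geq L^{-1400}\delta(c)\qquad(c\in\mathcal C).
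\end{equation}
By (4), there are $s_c\in S$ such that $b_c:=s_c-g(c)$ satisfies $|b_c|\leq C't(c)^{-197}\delta(c)$. Let $x_c$ be a point of $K$ nearest to $c$, and put
\[
f(z):=g'(z)\sum_{c\in\mathcal C}\frac{b_c}{g''(c)(z-c)}\Big(\frac{c-x_c}{z-x_c}\Big)^{150}.
\]
Then $f$ is holomorphic in $X$, and $f(c)=b_c$ for every $c\in\mathcal C$.
\end{definition}

\begin{lem}\label{fbound}
We have $|f|\leq C'M^{-46}\delta\,t^{-149}$ wherever $t\geq1/2$.
\end{lem}

\begin{proof}
For $c\in\mathcal C$ we have
\[
\Big|\frac{g'(z)}{z-c}\Big|\leq\frac{C\delta(z)}{d(z)d(c)} .
\]
This follows from the bound on $g'(z)$ if $|z-c|\geq d(c)/2$, and from the bound on $g''$ otherwise. By \eqref{second}, the term of $f$ indexed by $c$ is therefore at most
\[
C'\delta(z)\,t(c)^{-46}\,t(z)^{-1}\big(\rho/|z-x_c|\big)^{150}.
\]

By \eqref{second} and the bound on $g'''$, the disk $D(c,d(c)/C')$ contains no other critical point. Tile $\C$ by squares of side $\rho/10$. For a given square and a given $j$, there are then at most $C'$ points $c\in\mathcal C$ with $x_c$ in the square and $2^j\leq t(c)<2^{j+1}$. Summing $t(c)^{-46}$ over these points and over $j$ gives at most $C'M^{-46}$. Since $|z-x_c|\geq d(z)$, summing $(\rho/|z-x_c|)^{150}$ over the squares gives at most $Ct(z)^{-148}$.
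\end{proof}

Let $u$ be the function obtained from $f$ by Lemma \ref{vitushkin}. For large $M$ it is $(L^{-3000},149)$-small, and
\begin{equation}\label{uf}
|u-f|\leq C'M^{-46}\delta\,t^{-197}\quad\text{wherever }t\geq2 .
\end{equation}

Next we define $P=P_{N+1}$, whose purpose is to make the new zone non-degenerate. Each $h_x^{200}$ is $C$ times an atom. By Lemma \ref{sum}, there is $\theta_0=\theta_0(\alpha,c_0)>0$ such that
\[
P:=\theta_0\sum_{x\in\mathcal N}a_x\,\delta(x)\,h_x^{200}
\]
is $(\theta,197)$-small for every choice of $a_x\in\overline\D$.

\begin{lem}\label{lll}
The $a_x$ can be chosen so that $J(g+u+P,z)\geq10\mu(z)\delta(z)$ for all $z\in Z_{N+1}$.
\end{lem}

\begin{proof}
The zone $Z_{N+1}$ has two parts, on each of which $\mu$ is constant. Choose a maximal $\rho/(10A)$-separated set in each part, and denote the chosen points by $z_i$. Put $d_i:=d(z_i)$ and $\Delta_i:=D(z_i,d_i/10)$. Since $\rho/A\leq d_i<L\rho$, each part is covered by the disks centered in it.

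Choose the $a_x$ independently and uniformly in $\D$. Let $G_i$ be $g+u$ plus those terms of $P$ with $|x-z_i|\leq A\rho$. Let $\mathcal B_i$ be the event that
\[
d_i|G_i'(z)|+d_i^2|G_i''(z)|\leq100\,\mu(z_i)\delta(z_i)\quad\text{for some }z\in\Delta_i .
\]

We claim that some $x\in\mathcal N$ satisfies $|x-z_i|\leq C(d_i+\rho)$ and is at distance at least $10\rho$ from $D(z_i,d_i/2)$. If $d_i\geq20\rho$, a point of $\mathcal N$ nearest to $z_i$ will do. Otherwise, let $y\in K$ be nearest to $z_i$. By \eqref{thick}, $K\cap\overline D(y,C\rho)$ is not contained in $\overline D(y,50\rho)$ for a suitable $C$, and the claim follows.

For this $x$, \eqref{slow} shows that $\delta(x)$ is comparable to $\delta(z_i)$. Put $H:=\theta_0\delta(x)h_x^{200}$. By Lemma \ref{hlemma}, on $D(z_i,d_i/2)$ we have
\[
c\,\frac{d_i\,\rho^{200}}{(d_i+\rho)^{201}}\leq\frac{d_i|H'|}{\delta(z_i)}\leq C .
\]
Condition on all the coefficients other than $a_x$, and write $G_i=G+a_xH$. Since $|G-g|\leq2\theta\delta$, the Schwarz--Pick lemma gives $d_i|G'|\leq C\delta(z_i)$ on the same disk. After rescaling, Lemma \ref{sard} applies, with $\Lambda=CL^{12}$ if $d_i<\rho$ and with $\Lambda=CL^{200}$ if $d_i\geq\rho$. In either case $\mathbb P(\mathcal B_i)\leq CL^{-68}$.

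The event $\mathcal B_i$ is independent of the family of all $\mathcal B_{i'}$ with $|z_i-z_{i'}|>2A\rho$, and there are at most $CA^4=CL^{48}$ other indices $i'$. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} states that finitely many events of probability at most $p$, each independent of all but $D$ of the others, can be avoided simultaneously if $ep(D+1)\leq1$. So for large $L$ there is a choice of the $a_x$ for which no $\mathcal B_i$ occurs.

For this choice, \eqref{slow} gives $J(G_i,z)\geq20\mu(z_i)\delta(z)$ on $\Delta_i$. By Lemma \ref{sum} and Cauchy's estimates, the omitted terms of $P$ change $J$ by at most $CA^{-197}\delta(z)=CL^{-2364}\delta(z)$. This is less than $\mu(z_i)\delta(z)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sequence}]
Set $g_{N+1}:=g+u+P$. Then $|g_{N+1}-g|\leq2\theta\delta$, so $g_{N+1}$ maps into $\D$. Properties (2) and (3) hold by construction.

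To prove (1), let $s:=|z-w|/\rho$. Suppose first that $s\geq1$. Since $\varrho(g_{N+1},g)\leq5\theta$ everywhere, and $A^\alpha\geq2$ for large $L$,
\[
\varrho(g_{N+1}(z),g_{N+1}(w))\leq\log\big(1+(s/A)^\alpha\big)+10\theta\leq\log(1+s^\alpha).
\]
If $s\leq1$, then $|g(z)-g(w)|\leq C\delta(z)(s/A)^\alpha\leq\theta\delta(z)s^\alpha$. Hence $|g_{N+1}(z)-g_{N+1}(w)|\leq3\theta\delta(z)s^\alpha$, and the hyperbolic distance is at most $7\theta s^\alpha\leq\log(1+s^\alpha)$.

To prove (4), let $c'$ be a critical point of $g_{N+1}$. By Lemma \ref{persist}, $c'\notin Z_0$. Write $t$, $d$, $\delta$ for the values of these functions at $c'$. If $t\leq M$, then (4) follows from \eqref{mesh}. So let $t>M$, in which case $c'\in Z_1\cup\dots\cup Z_N$. We have
\[
d\,|g'(c')|=d\,|(u+P)'(c')|\leq C\delta t^{-149}.
\]
For large $M$, \eqref{morse} then gives $d^2|g''(c')|\geq L^{-1400}\delta/2$. By the bound on $g'''$ and Rouch\'e's theorem, $g$ has a critical point $c$ with $|c-c'|\leq C't^{-149}d$. In particular $c\in\mathcal C$, so $g(c)+f(c)=s_c$. Since $g'(c)=0$, the bound on $g''$ and Lemma \ref{fbound} give
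\[
|g(c')-g(c)|+|f(c')-f(c)|\leq C'\delta t^{-298}.
\]
Combining this with \eqref{uf} and the bound on $P$, we obtain
\[
|g_{N+1}(c')-s_c|\leq(\theta+C'M^{-46})\,\delta\,t^{-197}\leq\delta_{N+1}(c')\,t^{-197}
\]
for large $M$. None of the conditions imposed on $L$ and $M$ depends on $N$, so the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{sequence}(2), the $g_n$ converge locally uniformly on $X$. We now write $g$ for the limit. Passing to the limit in \eqref{morse} and \eqref{zonezero}, we see that $g$ is non-constant, maps into $\D$, has no critical point in $Z_0$, and satisfies
\begin{equation}\label{limit}
J(g,z)\geq L^{-1400}(1-|g(z)|)\qquad(z\in X\setminus Z_0).
\end{equation}
Thus all critical points of $g$ are simple. By Hurwitz's theorem, each is a limit of critical points of the $g_n$. Proposition \ref{sequence}(4) therefore shows that all critical values lie in $S$.

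For $z\in X\setminus Z_0$, consider the function
\[
\zeta\mapsto\frac{g(z+d(z)\zeta/2)-g(z)}{1-|g(z)|},\qquad\zeta\in\D .
\]
These functions are uniformly bounded, and by \eqref{limit} none of their locally uniform limits is constant. By compactness there is $\kappa\in(0,1)$ such that each of them has modulus greater than $\kappa$ on some circle $|\zeta|=r<1$.

Let $a\in\D$, and let $B$ be the disk of radius $\kappa(1-|a|)/4$ about $a$. A component of $g^{-1}(B)$ which contains a point $z\notin Z_0$ cannot cross the corresponding circle, so it lies in $D(z,d(z)/2)$. Every other component lies in the compact set $Z_0$. By Lemma \ref{criterion}, $g$ is a branched covering.

Finally, let $\pi:\D\to Y$ be the universal covering of a compact hyperbolic surface. Choose a finite set $S_0\subset Y$ meeting every ball of radius $\varepsilon$, and take $S=\pi^{-1}(S_0)$. Then $\pi\circ g$ is a branched covering with critical values in $S_0$. Since $K$ has no isolated points, $X$ has no punctures, and so $\pi\circ g$ is of finite type.
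\end{proof}

\begin{proof}[Proof of Corollary \ref{cantor}]
The natural measure on $K_\lambda$ gives mass comparable to $r^s$ to each disk of radius $r\leq\diam K_\lambda$ centered on $K_\lambda$, where $s=\dim K_\lambda$. So $K_\lambda$ is thick when $s>1$, and Theorem \ref{thmC} applies.

Now let $s\leq1$, that is, $\lambda\leq1/4$. Then every bounded holomorphic function on $X_\lambda$ is constant. For $\lambda<1/4$ this is Painlev\'e's theorem, since $K_\lambda$ has zero length. For $\lambda=1/4$ it is a theorem of Garnett \cite{Ga}.

For each square $Q$ of generation $n\geq1$, the annulus
\[
\{z:0<\dist(z,Q)<(1-2\lambda)\lambda^{n-1}/3\}
\]
lies in $X_\lambda$. Its modulus depends only on $\lambda$, and tends to $\infty$ as $\lambda\to0$. So its core curve has hyperbolic length at most some $\ell(\lambda)$ in $X_\lambda$, where $\ell(\lambda)\to0$ as $\lambda\to0$. Any loop in $X_\lambda$ lies outside all the core curves of some generation. Hence the core curves normally generate $\pi_1(X_\lambda)$.

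Suppose that every closed geodesic of $Y$ is longer than $\ell(\lambda)$. By the Schwarz lemma, a holomorphic map $X_\lambda\to Y$ is then trivial on $\pi_1$. It lifts to a bounded function, and so it is constant. For fixed $Y$, the hypothesis holds for all small $\lambda$. For fixed $\lambda$, it holds for a suitable finite cover of any compact hyperbolic surface, because surface groups are residually finite.
\end{proof}

\appendix
\section{}

We record the notion of branched covering used above, which is that of \cite{BR}, together with a criterion for verifying it.

\begin{definition}
A surjective holomorphic map $f:X\to Y$ is a \emph{branched covering} if every point of $Y$ has a simply connected neighborhood $B$ such that each component of $f^{-1}(B)$ is simply connected and is mapped properly onto $B$, by a map topologically equivalent to $z\mapsto z^k$ for some $k\geq1$.
\end{definition}

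\begin{lem}\label{criterion}
Let $f:X\to Y$ be holomorphic and non-constant, with critical values in a closed discrete set $S$. Suppose that every $y\in Y$ has a neighborhood whose preimage has only relatively compact components. Then $f$ is a branched covering.
\end{lem}

\begin{proof}
Shrink the neighborhood to a disk $B$ with $B\cap S\subset\{y\}$. Each component of $f^{-1}(B)$ is mapped properly onto $B$, and is a finite connected covering over $B\setminus\{y\}$. So the map on that component is equivalent to a power map. It also follows that $f(X)$ is closed. Being open as well, it equals $Y$.
\end{proof}

A branched covering with critical values in a closed discrete set $S$ is a covering map over the complement of $S$, and any disk containing at most one point of $S$ may serve as $B$. Consequently a composition $g\circ f$ of two such maps is again a branched covering, provided that the critical values of $g$ and the images under $g$ of the critical values of $f$ lie in a closed discrete set. This is the case for every composition in the paper.

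\begin{thebibliography}{Myr49}

\bibitem[Ahl50]{Ah} L. V. Ahlfors, \emph{Open Riemann surfaces and extremal problems on compact subregions}, Comment. Math. Helv. \textbf{24} (1950), 100--134.

\bibitem[AS16]{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem[Bis14]{Bi14} C. J. Bishop, \emph{True trees are dense}, Invent. Math. \textbf{197} (2014), 433--452.

\bibitem[Bis15]{Bi15} C. J. Bishop, \emph{Constructing entire functions by quasiconformal folding}, Acta Math. \textbf{214} (2015), 1--60.

\bibitem[BR26]{BR} C. J. Bishop and L. Rempe, \emph{Non-compact Riemann surfaces are equilaterally triangulable}, Invent. Math. \textbf{244} (2026); arXiv:2103.16702.

\bibitem[Don96]{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[Ear67]{Ea} C. J. Earle, \emph{Reduced Teichm\"uller spaces}, Trans. Amer. Math. Soc. \textbf{126} (1967), 54--63.

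\bibitem[Eps93]{Ep} A. L. Epstein, \emph{Towers of finite type complex analytic maps}, Ph.D. thesis, City University of New York, 1993.

\bibitem[Gar70]{Ga} J. Garnett, \emph{Positive length but zero analytic capacity}, Proc. Amer. Math. Soc. \textbf{24} (1970), 696--699.

\bibitem[Mat95]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[Myr49]{My} P. J. Myrberg, \emph{\"Uber die analytische Fortsetzung von beschr\"ankten Funktionen}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{58} (1949).

\bibitem[Pom79]{Po} Ch. Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. \textbf{32} (1979), 192--199.

\bibitem[Rau59]{Ra} H. E. Rauch, \emph{Weierstrass points, branch points, and moduli of Riemann surfaces}, Comm. Pure Appl. Math. \textbf{12} (1959), 543--560.

\bibitem[Sze22]{Sz} G. Szeg\H{o}, \emph{\"Uber Potenzreihen mit endlich vielen verschiedenen Koeffizienten}, Sitzungsber. Preuss. Akad. Wiss. (1922), 88--91.

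\bibitem[Vit67]{Vi} A. G. Vitushkin, \emph{The analytic capacity of sets in problems of approximation theory}, Russian Math. Surveys \textbf{22} (1967), no. 6, 139--200.

\end{thebibliography}

\end{document}
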